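\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}

\title[Torsion-free amenable groups with isomorphic $C^*$-algebras]{Torsion-free amenable groups are not determined by their $C^*$-algebras}
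\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $C^*$-superrigidity fails for torsion-free amenable groups. The finite-index subgroups of the rational $ax+b$ group $\Q\rtimes\Q_{>0}$ are pairwise non-isomorphic, yet their $C^*$-algebras are all isomorphic. There are also continuum many pairwise non-isomorphic finitely generated torsion-free solvable groups with isomorphic $C^*$-algebras. In particular, the groupoid reconstruction theorem of Carlsen, Ruiz, Sims and Tomforde does not extend from abelian to metabelian isotropy. The proof identifies the smallest nonzero ideal of each of these group $C^*$-algebras with the Razak--Jacelon algebra.
\end{abstract}

\maketitle

\section{Introduction}

Carlsen, Ruiz, Sims and Tomforde \cite[Theorem 3.3]{CRST} proved that a second-countable locally compact Hausdorff \'etale groupoid $\mathcal G$ can be reconstructed from the pair $(C^*_r(\mathcal G),C_0(\mathcal G^{(0)}))$, provided that the interior of its isotropy is torsion-free and abelian. Torsion has to be excluded, because the two groups of order four have isomorphic $C^*$-algebras. Whether commutativity is needed is a harder question. For groupoids with one unit it is the \emph{$C^*$-superrigidity problem}, highlighted by Ioana, Popa and Vaes \cite{IPV}: is a torsion-free group determined by its reduced $C^*$-algebra?

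\subsection*{Previous results}
The answer is yes for torsion-free abelian groups (Scheinberg \cite{Sch}), for finitely generated torsion-free two-step nilpotent groups (Eckhardt--Raum \cite{ER}), for free nilpotent groups (Omland \cite{Om}), and for certain virtually abelian groups (see the references in \cite{CHS}). It is also yes for various non-amenable groups, beginning with those of Chifan and Ioana \cite{CI}. In the purely algebraic setting, Steinberg \cite{St} extended groupoid reconstruction to a class that allows all left-orderable isotropy groups.

The first torsion-free counterexamples were found very recently by Curda, Hua and Slutsky \cite{CHS}. Building on the free absorption theorems of Hirshberg--Phillips \cite{HP} and Shlyakhtenko \cite{Shl}, they showed that free products of infinite countable groups, in particular non-abelian free groups, are not $C^*$-superrigid. See also \cite{ELN} for the classification of reduced free products. These results concern reduced free products, so the groups involved contain free subgroups and the algebras are not nuclear. As far as we know, the problem remained open for amenable groups, and no two non-isomorphic torsion-free groups were known to have isomorphic full $C^*$-algebras.

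\subsection*{New results}
We settle both questions. For an amenable group $G$ we write $C^*(G)$ for its full $C^*$-algebra, which equals the reduced one.

\begin{main}\label{A}
The groups
\[
\Q\rtimes H=\left\{\begin{pmatrix}a&b\\0&1\end{pmatrix}: a\in H,\ b\in\Q\right\},
\]
where $H$ runs over the continuum many finite-index subgroups of $\Q_{>0}$, are pairwise non-isomorphic torsion-free metabelian groups, and their $C^*$-algebras are all isomorphic. Moreover,
\[
C^*(\K\rtimes H)\cong C^*(\Q\rtimes\Q_{>0})
\]
for every number field $\K$ and every torsion-free subgroup $H$ of finite index in $\K^\times$.
\end{main}

For a concrete pair, let $H$ consist of the positive rationals of even $2$-adic valuation. In $\Q\rtimes\Q_{>0}$ some nontrivial element is conjugate to its square. In the index-two subgroup $\Q\rtimes H$ no such element exists.

The phenomenon is not caused by infinite generation.

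\begin{main}\label{B}
There are continuum many pairwise non-isomorphic finitely generated torsion-free solvable groups whose $C^*$-algebras are all isomorphic. They can be taken to be left-orderable, with five generators and derived length at most four.
\end{main}

Both results follow from a classification theorem. Let $V\neq0$ be a countable $\Q$-vector space, regarded as a discrete group, and identify $\Q^\times$ with the scalars in $\GL(V)$. The dual group $\widehat V$ is compact, connected and metrisable. The group $\GL(V)$ acts on it by $\langle gx,v\rangle=\langle x,g^{-1}v\rangle$ and preserves the Haar probability measure $m$. Write $0$ for the trivial character and put
\[
X=\widehat V\setminus\{0\}.
\]

\begin{dfn}
A pair $(V,H)$ with $H\le\GL(V)$ is \emph{admissible} if
\begin{enumerate}
\item[(A1)] $H$ is countable, amenable and torsion-free;
\item[(A2)] $\Lambda:=H\cap\Q^\times$ has finite index in $\Q^\times$;
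\item[(A3)] $H$ acts minimally on $X$, and every $H$-invariant Radon measure on $X$, finite or not, is a multiple of $m$.
\end{enumerate}
\end{dfn}

Let $\cW$ denote the Razak--Jacelon algebra \cite{Jac}.

\begin{main}\label{C}
\begin{enumerate}
\item If $(V,H)$ is admissible, then the kernel of $C^*(V\rtimes H)\to C^*(H)$ is the smallest nonzero closed ideal of $C^*(V\rtimes H)$, and it is isomorphic to $\cW$.
\item If $(V_1,H_1)$ and $(V_2,H_2)$ are admissible, then
\[
C^*(V_1\rtimes H_1)\cong C^*(V_2\rtimes H_2)\iff C^*(H_1)\cong C^*(H_2).
\]
In that case the isomorphism on the left can be chosen to preserve the canonical traces and the trivial representations.
\end{enumerate}
\end{main}

So for admissible pairs the $C^*$-algebra retains no information about the module $V$. We record three consequences.

\begin{maincor}\label{D}
\begin{enumerate}
\item There are continuum many pairwise non-isomorphic minimal amenable second-countable Hausdorff \'etale groupoids, with Cantor unit space and torsion-free metabelian isotropy, whose $C^*$-algebras are isomorphic by diagonal-preserving isomorphisms.
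\item The complex group algebras of the groups in Theorem~\ref{B} are pairwise non-isomorphic, although their $C^*$-completions are isomorphic.
\item The $C^*$-algebra of a finitely generated torsion-free solvable group does not determine whether the group has solvable word problem.
\end{enumerate}
\end{maincor}

We do not obtain finitely presented, polycyclic or nilpotent examples.

\subsection*{Method}
The $C^*$-algebra of a nontrivial amenable group is never simple, so the classification of simple nuclear $C^*$-algebras does not apply to it. We apply that classification to the ideal $J=C_0(X)\rtimes H$ instead. Condition (A3) makes $J$ simple with a unique trace, and the scalars force its $K$-theory to vanish (Section~\ref{sec:ideal}).

The main work is to prove that $J$ absorbs the Jiang--Su algebra $\cZ$ (Sections~\ref{sec:comp} and~\ref{sec:Z}). The usual theorems on crossed products do not cover this situation: $X$ is not compact, it may be infinite-dimensional, and the action need not be free. Once $J\cong\cW$ is known, the extension theory of Lin--Ng \cite{LN} and Gabe--Lin--Ng \cite{GLN} shows that the way $C^*(H)$ is attached to $J$ does not depend on $V$ (Section~\ref{sec:ext}). Section~\ref{sec:ex} constructs the groups.

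\section{Results that we quote}

We write $\precsim$ for Cuntz subequivalence. We use the standard fact that $\|a-b\|<\eps$ implies $(a-\eps)_+\precsim b$ for positive $a,b$.

\medskip\noindent\textbf{(R1)} \cite{CLS}; the notion is from \cite{AGJP}.
Let $A\neq\C$ be separable, simple and nuclear. Suppose that for all $n\ge2$, $\eps>0$, finite $\mathfrak F\subset A$ and nonzero $a,b\in A_+$ there is a completely positive contractive (c.p.c.) order zero map $\varphi\colon M_n\to A$ with
\[
(b^2-b\varphi(1)b-\eps)_+\precsim a,\qquad \|[\varphi(z),y]\|<\eps\quad(y\in\mathfrak F,\ \|z\|\le1).
\]
Then $A\cong A\otimes\cZ$.

\medskip\noindent\textbf{(R2)} \cite{EGLN} together with \cite{CE}.
Let $A$ be a separable, simple, nuclear, $\cZ$-stable $C^*$-algebra that satisfies the UCT and has $K_*(A)=0$. If $A$ has a unique tracial state and no unbounded densely defined lower semicontinuous traces, then $A\cong\cW$.

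\medskip\noindent\textbf{(R3)} \cite[Theorem B and Example C]{GLN}.
Let $\pi\colon M(\cW)\to M(\cW)/\cW$ be the quotient map. The tracial state $\tau_{\cW}$, extended to $M(\cW)$, gives isomorphisms $K_0(M(\cW)/\cW)\cong K_0(M(\cW))\cong\R$. Let $I$ be separable and nuclear and satisfy the UCT. Let $\beta_1,\beta_2\colon I\to M(\cW)/\cW$ be injective $*$-homomorphisms whose ranges do not contain $1$. If they induce the same map $K_0(I)\to\R$, then $\beta_2=\pi(u)\beta_1(\cdot)\pi(u)^*$ for some unitary $u\in M(\cW)$.

\medskip\noindent\textbf{(R4)}
Let $H$ be countable, torsion-free and amenable. The Higson--Kasparov theorem \cite{HK} has the following standard consequences.
\begin{enumerate}
\item[(a)] If $H$ acts on a separable $C^*$-algebra $B$ with $K_*(B)=0$, then $K_*(B\rtimes H)=0$. This is the going-down principle \cite{CEO,MN}.
\item[(b)] The canonical trace and the trivial representation induce the same map on $K_0(C^*(H))$. This uses Atiyah's $L^2$-index theorem \cite{At}.
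\end{enumerate}
In addition, $C_0(Y)\rtimes H$ satisfies the UCT for every second-countable locally compact Hausdorff $H$-space $Y$ \cite{Tu}.

\medskip\noindent\textbf{(R5)} \cite[Proposition 2.1]{OPR}.
Let $f,f'$ be elements of a positively ordered abelian monoid, with $f\le nf'$ for some $n$. Suppose that $\phi(f)<1$ for every additive order-preserving map $\phi$ into $[0,\infty]$ with $\phi(f')=1$. Then $(N+1)f\le Nf'$ for some $N\ge1$.

\medskip\noindent\textbf{(R6)} Ornstein--Weiss and Dye; see \cite[Chapter 4]{KL}.
Let $n\ge2$. The orbit relation of an essentially free ergodic measure-preserving action of a countably infinite amenable group on a standard probability space is isomorphic, modulo null sets, to the tail equivalence relation on $(\Z/n)^{\N}$ with the uniform product measure.

\section{The ideal and its invariants}\label{sec:ideal}

For $x\in X$ put
\[
W_x=\{v\in V:\langle x,qv\rangle=1\text{ for all }q\in\Q\}.
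\]
This is a proper subspace of $V$.

\begin{lem}\label{basic}
\begin{enumerate}
\item The fixed-point set of any $g\in\GL(V)\setminus\{1\}$ is $m$-null. The group $\Q^\times$ acts freely on $X$.
\item Every infinite subgroup of $\Q^\times$ acts ergodically on $(\widehat V,m)$.
\item Let $\Lambda$ have finite index in $\Q^\times$ and let $x\in X$. Then every neighbourhood of $x$ contains infinitely many points of $\Lambda x$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The fixed-point set is a proper closed subgroup of a connected compact group, so it is null. A character fixed by a scalar $\lambda\ne1$ is trivial on $(\lambda-1)V=V$.

(2) All orbits in $V\setminus\{0\}$ are infinite, so an invariant $L^2$-function has only a constant Fourier term.

(3) The set $\Q^\times x\cup\{0\}$ is a subgroup of $\widehat V$ with annihilator $W_x$. Its closure is therefore $Y=\widehat{V/W_x}$. This is a nontrivial connected group, so it has no isolated points. Hence $\Q^\times x$ is dense in $Y$, and finitely many sets $q\,\overline{\Lambda x}$ cover $Y$. So $\overline{\Lambda x}$ has positive Haar measure in $Y$. By (2), applied to $V/W_x$, it has full measure. Thus $\Lambda x$ is dense in the perfect space $Y$.
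\end{proof}

From here to the end of Section~\ref{sec:Z}, fix an admissible pair $(V,H)$ and put $G=V\rtimes H$. The subgroup $\Lambda$ is central in $H$. The Fourier transform identifies $C^*(G)$ with $C(\widehat V)\rtimes H$, and we get an exact sequence
\[
0\longrightarrow J:=C_0(X)\rtimes H\longrightarrow C^*(G)\longrightarrow C^*(H)\longrightarrow0,
\]
split by the inclusion $C^*(H)\subset C^*(G)$. Write $u_g$ $(g\in H)$ for the canonical unitaries and $\E$ for the canonical faithful conditional expectation onto $C(\widehat V)$. The canonical trace of $C^*(G)$ is $\tau=m\circ\E$. Since $m(X)=1$, its restriction to $J$ is a state.

\begin{prop}\label{inv}
The algebra $J$ is separable, simple and nuclear, satisfies the UCT, and has $K_*(J)=0$. Every densely defined lower semicontinuous trace on $J$ is a multiple of $\tau|_J$. Every nonzero closed ideal of $C^*(G)$ contains $J$.
\end{prop}

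\begin{proof}
Nuclearity and the UCT follow from amenability. The action on $X$ is minimal, and it is topologically free by Lemma~\ref{basic}(1). So $J$ is simple \cite{AS}.

Choose an approximate unit $(e_n)$ for $J$ consisting of positive contractions in $C_c(X)$. Then $\tau(e_n)\to1$. If $b\in C^*(G)_+$ annihilates $J$, then $\tau(b)=\lim\tau(be_n)=0$, and so $b=0$. Hence every nonzero closed ideal meets $J$ nontrivially, and therefore contains it.

\emph{Traces.} Let $\rho$ be a densely defined lower semicontinuous trace on $J$. It is finite on the Pedersen ideal, which contains $C_c(X)$. It therefore restricts to an invariant Radon measure on $X$, which is $cm$ for some $c\ge0$. For $b\in J_+$ we get $\rho(b)\le\liminf\rho(e_nbe_n)\le c\|b\|$. So $\rho$ is bounded.

Let $g\neq1$. If the support of $f\in C_c(X)$ contains no fixed point of $g$, then a partition of unity and the trace identity give $\rho(fu_g)=0$. Such functions $f$ are dense in $L^2(m)$, because the fixed-point set is closed and null. By the Cauchy--Schwarz inequality, $|\rho(fu_g)|\le c\|f\|_{L^2(m)}$ for all $f\in C_c(X)$. So $\rho(fu_g)=0$ for all $f$, and $\rho=c\,\tau|_J$.

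\emph{$K$-theory.} There is a natural isomorphism $K_*(C^*(V))\cong\bigwedge^*_{\Z}V$, since this holds for $\Z^d$ and passes to direct limits. Thus $K_*(C_0(X))=\bigoplus_{k\ge1}\bigwedge^kV$, which is a rational vector space. Choose $s\in\Lambda$ with $s>1$. It acts on $\bigwedge^kV$ as multiplication by $s^k$, so $1-s_*$ is invertible on $K_*(C_0(X))$. By the Pimsner--Voiculescu sequence, $B=C_0(X)\rtimes_s\Z$ has zero $K$-theory.

Since $s$ is central, $H$ acts on $B$, and $K_*(B\rtimes H)=0$ by (R4)(a). Now $B\rtimes H=C_0(X)\rtimes(\Z\times H)$. The element $(1,s^{-1})$ acts trivially on $X$ and generates a direct complement of $H$ in $\Z\times H$. So $B\rtimes H\cong J\otimes C(\T)$, and $K_*(J)=0$.
\end{proof}

\section{Comparison}\label{sec:comp}

Let $K\subset X$ be compact and $O\subset X$ open. Write $K\prec O$ if there are finitely many compact sets $K_i$ covering $K$ and elements $g_i\in H$ such that the sets $g_iK_i$ are pairwise disjoint and contained in $O$. The $K_i$ can then be enlarged slightly, so some compact neighbourhood $K'$ of $K$ also satisfies $K'\prec O$. If $K\prec O$, $K'\prec O'$ and $O\cap O'=\emptyset$, then $K\cup K'\prec O\cup O'$.

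\begin{prop}\label{comp}
For every nonempty open $O\subset X$ there is $\delta>0$ such that $K\prec O$ for every compact $K\subset X$ with $m(K)<\delta$.
\end{prop}

Uniqueness of the invariant measure will show that many copies of $K$ fit into fewer copies of $O$. We then use the central subgroup $\Lambda$ to remove the multiplicity. The idea of obtaining comparison from an infinite normal subgroup is due to Naryshkin \cite{Nar}, in the compact case. The use of augmenting paths and slow growth in Lemma~\ref{cancel} follows Downarowicz--Zhang \cite{DZ}; see also \cite{EL}.

\subsection*{Sets with negligible boundary}
Call a compact set $D\subset X$ \emph{wandering} if it meets each $\Lambda$-orbit at most once. By freeness, this means that the sets $\lambda D$, $\lambda\in\Lambda$, are pairwise disjoint. Call a set \emph{sparse} if it is a finite union of compact wandering sets. Sparse sets are $m$-null. Both classes are closed under taking closed subsets. They are also $H$-invariant, because $\Lambda$ is central.

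Let $\cB$ be the family of Borel subsets of $X$ that have compact closure in $X$ and sparse boundary. It is $H$-invariant and closed under finite unions, intersections and differences.

\begin{lem}\label{sparse}
\begin{enumerate}
\item The open members of $\cB$ form a base for the topology of $X$.
\item If $D$ is sparse and $O\subset X$ is open and nonempty, then $D\prec O$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $v\in V$, and let $z\in\T$ not be a root of unity. The set $\{x\in\widehat V:\langle x,v\rangle=z\}$ is a compact subset of $X$. Suppose it contains $x$ and $\lambda x$, where $\lambda^{-1}=k/l$ with $k,l\in\Z$. Then $z^l=\langle x,kv\rangle=z^k$, so $\lambda=1$. Thus this set is wandering.

Consider the sets $\{x:\langle x,v\rangle\in I\}$, where $I$ is an open arc whose endpoints are not roots of unity. Their finite intersections form a base for $\widehat V$ and have sparse boundary. Those whose closure avoids $0$ form a base for $X$.

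(2) By minimality and compactness, $D=\bigcup_{i=1}^rg_i^{-1}D_i$ for some $g_i\in H$ and compact wandering sets $D_i\subset O$. It suffices to write each $D_i$ as a finite union of compact sets $D_{i,\lambda}$, indexed by elements $\lambda\in\Lambda$, so that all the sets $\lambda D_{i,\lambda}$ are pairwise disjoint and lie in $O$.

Suppose this has been done for the indices below $i$, and let $C$ be the union of the sets placed so far. Then $C$ is sparse, so it meets each $\Lambda$-orbit in a finite set. By Lemma~\ref{basic}(3), the open sets $\lambda^{-1}(O\setminus C)$ cover $D_i$. Shrink a finite subcover to a cover by compact sets $D_{i,\lambda}\subset D_i\cap\lambda^{-1}(O\setminus C)$. The sets $\lambda D_{i,\lambda}$ lie in $O\setminus C$, and they are pairwise disjoint because $D_i$ is wandering.
\end{proof}

By part (1), freeness and compactness, the following holds.
\begin{equation}\label{colour}
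\parbox{0.82\textwidth}{For every finite $\Omega\subset\Lambda$, each member of $\cB$ has a finite partition into sets $A\in\cB$ with $A\cap\lambda A=\emptyset$ for all $\lambda\in\Omega\setminus\{1\}$.}
\end{equation}

\subsection*{Equidecompositions}
Let $\cS$ be the additive monoid of functions on $X$ generated by the indicators $1_A$, $A\in\cB$. For $f\in\cS$ put
\[
[f]=\{(x,k)\in X\times\N:1\le k\le f(x)\}.
\]
Let $\Gamma$ be $H$ or $\Lambda$. A map from a subset of $[f]$ to $[f']$ is \emph{piecewise $\Gamma$} if its domain has a finite partition into sets $A\times\{k\}$, $A\in\cB$, on each of which it has the form $(x,k)\mapsto(gx,l)$ with $g\in\Gamma$ and $l$ fixed. Write $f\le_\Gamma f'$ if there is a piecewise $\Gamma$ injection $[f]\to[f']$.

This relation is transitive and compatible with addition, and it holds whenever $f\le f'$ pointwise. It holds exactly when we can write $f=\sum_i1_{A_i}$ with $\sum_i1_{g_iA_i}\le f'$, where $A_i\in\cB$ and $g_i\in\Gamma$. Since $\Lambda$ is central, $\le_\Lambda$ is preserved when both sides are translated by the same element of $H$.

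\begin{lem}\label{frac}
If $A,B\in\cB$ and $4m(A)<m(B)$, then $4N\,1_A\le_HN\,1_B$ for some $N\ge1$.
\end{lem}

\begin{proof}
The set $B$ has positive measure and null boundary, so it has interior points. By minimality, every $f\in\cS$ satisfies $f\le_Hn1_B$ for some $n$.

Let $\phi\colon\cS\to[0,\infty]$ be additive and $\le_H$-monotone, with $\phi(1_B)=1$. Then $\phi$ is finite and defines an invariant finitely additive measure on $\cB$. Every function in $C_c(X)$ is a uniform limit of $\cB$-simple functions supported in one fixed member of $\cB$. So integration against $\phi$ defines an invariant Radon measure, which is $cm$ for some $c$ by (A3). For $E\in\cB$ we have $cm(E^\circ)\le\phi(1_E)\le cm(\overline E)$. Since $\partial E$ is null, $\phi(1_E)=cm(E)$. Hence $\phi(4\cdot1_A)=4m(A)/m(B)<1$. Now apply (R5) to the ordered monoid associated with the preorder $\le_H$.
\end{proof}

\begin{lem}[Cancellation]\label{cancel}
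If $f,f'\in\cS$ and $2Nf\le_\Lambda Nf'$ for some $N\geq1$, then $f\le_\Lambda f'$.
\end{lem}

\begin{proof}
Let $\Omega\subset\Lambda$ be a finite symmetric set containing $1$ and the elements used in the given injection. Form the bipartite graph with left vertex set $[f]$ and right vertex set $[f']$, in which $(x,k)$ is joined to $(y,l)$ when $y\in\Omega x$. For finite $Y\subset X$, the hypothesis gives $2\sum_{x\in Y}f(x)\le\sum_{y\in\Omega Y}f'(y)$. So every finite set $Z$ of left vertices has at least $2|Z|$ neighbours.

Since $\Lambda$ is abelian, $|\Omega^r|\le(r+1)^{|\Omega|}$. The functions $f,f'$ are bounded, so we can fix $R$ such that every ball of radius $2R$ in the graph has fewer than $2^R$ vertices.

We claim that for any matching and any unmatched left vertex $z$, there is an augmenting path of length less than $2R$ starting at $z$. Suppose not. Let $Z_j$ be the set of left vertices reachable from $z$ by an alternating path of length at most $2j$. For $j<R$, every neighbour of $Z_j$ is matched, and its partner lies in $Z_{j+1}$. Thus $|Z_{j+1}|\ge2|Z_j|$. This gives $|Z_R|\ge2^R$, a contradiction.

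By \eqref{colour}, applied to $\Omega^{4R}$, we can partition $[f]$ into finitely many classes $A\times\{k\}$, $A\in\cB$, such that distinct vertices of one class are at distance greater than $4R$. A path with a given initial vertex is encoded by a word in the finite alphabet $\Omega\times\{1,\dots,\max(f+f')\}$. Fix an ordering of the words of length less than $2R$.

Start with the empty matching and treat the classes in turn. For each unmatched vertex of the current class, choose the augmenting path from it whose word comes first. These paths are pairwise disjoint, so we can switch the matching along all of them at once. Afterwards the whole class is matched, and vertices that were matched remain matched.

Each choice is determined by membership in finitely many translates of sets from $\cB$. So, by induction, the matching is piecewise $\Lambda$ at every stage. The final matching is the required injection.
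\end{proof}

\begin{lem}[Division]\label{divide}
Let $A\in\cB$, let $K\subset A^\circ$ be compact, and let $M\ge1$. There are sets $E_1,\dots,E_M\in\cB$ covering $K$ such that $M1_{E_j}\le_\Lambda2\cdot1_A$ for each $j$.
\end{lem}

\begin{proof}
Choose $A_0\in\cB$ with $K\subset A_0$ and $\overline{A_0}\subset A^\circ$. By Lemma~\ref{basic}(3) and compactness, there is a finite symmetric set $\Omega\subset\Lambda$ containing $1$ such that $|\Omega x\cap A|\ge M$ for all $x\in A_0$.

Partition $A_0$ into sets $C_1,\dots,C_r$ as in \eqref{colour}, applied to $\Omega^2$. Put
\[
C_i'=C_i\setminus\Omega^2(C_1'\cup\dots\cup C_{i-1}'),\qquad C=\bigcup_iC_i'\in\cB.
\]
Then the sets $\Omega c$, $c\in C$, are pairwise disjoint, and $A_0\subset\Omega^2C$.

Enumerate $\Omega^2$, listing the elements of $\Omega$ first. Assign each $x\in A\cap\Omega^2C$ to the point $\lambda^{-1}x$, where $\lambda$ is the first element with $\lambda^{-1}x\in C$. Let $P_c\subset\Omega^2c$ be the set of points assigned to $c$. It contains $\Omega c\cap A$, so $|P_c|\ge M$.

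Order $P_c$ using the enumeration of $\Omega^2$, and colour its points cyclically with $1,\dots,M$. Let $E_j$ be the set of all points of colour $j$. These sets cover $A_0$, and
\[
M\,|E_j\cap P_c|\le M\lceil|P_c|/M\rceil\le2|P_c|.
\]
Only finitely many shapes $\{\lambda:\lambda c\in P_c\}$ occur, and the set of $c\in C$ with a given shape belongs to $\cB$. Hence $E_j\in\cB$. For each shape, choose an injection from $M$ copies of $E_j\cap P_c$ into two copies of $P_c$. Together these show that $M1_{E_j}\le_\Lambda2\cdot1_A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{comp}]
Choose pairwise disjoint nonempty open sets $B,O_1,O_2\subset O$ with $B\in\cB$, and put $\delta=m(B)/4$. Let $K$ be compact with $m(K)<\delta$. Choose $A\in\cB$ with $K\subset A$ and $m(A)<\delta$.

Take $N$ from Lemma~\ref{frac} and put $M=4N$. Passing to a common refinement of the partitions of the $M$ copies of $A$, we get a finite partition $A=\bigsqcup_iA_i$ in $\cB$ and elements $g_{ij}\in H$ with
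\[
\sum_i\sum_{j=1}^M1_{g_{ij}A_i}\le N1_B .
\]

By Lemma~\ref{sparse}(2), the set $\bigcup_i\partial A_i$ has a relatively compact open neighbourhood $U_1$ with $\overline{U_1}\prec O_1$. The set $\overline{A_i}\setminus U_1$ is a compact subset of $A_i^\circ$. By Lemma~\ref{divide} it is covered by sets $E_{i1},\dots,E_{iM}\in\cB$ with $M1_{E_{ij}}\le_\Lambda2\cdot1_{A_i}$. Put $f=\sum_{i,j}1_{g_{ij}E_{ij}}$. Since $\Lambda$ is central,
\[
4Nf\le_\Lambda2\sum_{i,j}1_{g_{ij}A_i}\le2N1_B .
\]
Lemma~\ref{cancel} gives $f\le_\Lambda1_B$. Hence $\sum_{i,j}1_{E_{ij}}\le_H1_B$.

It follows that $K\setminus U_1$ is covered by finitely many sets $B_l\in\cB$ that have pairwise disjoint translates in $B$. Choose a relatively compact open neighbourhood $U_2$ of $\bigcup_l\partial B_l$ with $\overline{U_2}\prec O_2$. The compact sets $\overline{B_l}\setminus U_2\subset B_l$ show that $K\setminus(U_1\cup U_2)\prec B$. Therefore $K\prec B\cup O_1\cup O_2\subset O$.
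\end{proof}

\section{The ideal is the Razak--Jacelon algebra}\label{sec:Z}

We next build almost central order zero maps. Constructing them from towers is a standard idea; compare \cite{Kerr}. What matters here is that $\varphi(1)$ is a function on $X$, so that Proposition~\ref{comp} applies to the remainder. We index the matrix units $e_{ij}$ of $M_n$ by $\Z/n$.

\begin{prop}\label{oz}
Let $n\ge2$ and $\eps,\delta>0$, and let $F\subset H$ and $\cF\subset C_0(X)$ be finite. There is a c.p.c.\ order zero map $\varphi\colon M_n\to J$ such that
\begin{enumerate}
\item $h:=\varphi(1)$ belongs to $C_c(X)$, and $m(\{h\neq1\})<\delta$;
\item $\|[\varphi(e_{ij}),u_g]\|\le\eps$ and $\|[\varphi(e_{ij}),f]\|\le\eps$ for all $i,j$, all $g\in F$ and all $f\in\cF$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $F$ is symmetric and contains $1$. Choose an integer $L\ge1/\eps$, and then $\eta>0$ with $(n|F|)^L\eta<\delta$.

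\emph{Step 1: a measurable tower.} By Lemma~\ref{basic} and (R6), we may discard an invariant null set so that the action is free and the orbits are identified with tail classes in $(\Z/n)^{\N}$. For $k\in\N$, let $c(x)$ be the $k$th coordinate of $x$, and let $T$ add $1$ to this coordinate. Define measurable maps $\gamma_r$ into $H$, for $r\in\Z/n$, by $T^rx=\gamma_r(x)x$. Consider the conditions
\begin{equation}\label{good}
c(gx)=c(x),\qquad\gamma_r(gx)\,g=g\,\gamma_r(x),\qquad|f(T^rx)-f(x)|<\eps
\end{equation}
for all $g\in F$, $r\in\Z/n$ and $f\in\cF$. By freeness, the middle condition says that $T^rgx=gT^rx$.

Each $f$ is a limit in measure of functions of finitely many coordinates. Each $g$ has the form $x\mapsto x+\omega(x)$ with $\omega$ a measurable map into the countable group $\bigoplus_{\N}\Z/n$. Off a set of arbitrarily small measure, $\omega$ agrees with a function of finitely many coordinates. Therefore the measure of the set where \eqref{good} holds tends to $1$ as $k\to\infty$. Fix $k$ for which it exceeds $1-\eta/2$.

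\emph{Step 2: an open tower.} By inner regularity, we can choose finitely many disjoint sets $C_l\subset c^{-1}(0)$, compact in $X$, such that each $\gamma_r$ takes a constant value $g_{l,r}$ on $C_l$ and the set
\[
C=\bigsqcup_{l,r}g_{l,r}C_l
\]
has measure greater than $1-\eta/(2|F|)$. Note that $g_{l,0}=1$. Choose open sets $U_l\supset C_l$ in $X$ such that the sets $g_{l,r}U_l$ are still pairwise disjoint, and let $Y$ be their union.

Redefine $c$, $\gamma_r$ and $T$ on $Y$ as follows. On $g_{l,j}U_l$ put $c=j$ and $\gamma_r=g_{l,j+r}g_{l,j}^{-1}$, and put $Tx=\gamma_1(x)x$. The new maps agree with the old ones on $C$. Now $c$ and $\gamma_r$ are locally constant, and $T$ is a measure-preserving homeomorphism of $Y$ with $T^n=\mathrm{id}$ and $T^rx=\gamma_r(x)x$.

Let $Y_0$ be the set of $x$ such that $Fx\subset Y$ and \eqref{good} holds for the new maps. It is open. It contains every $x$ that satisfied the old conditions and has $Fx\subset C$. So $m(Y_0)>1-\eta$.

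\emph{Step 3: a cut-off function.} Define
\[
Y_{p+1}=\bigcap_{r\in\Z/n}T^r\Big(\bigcap_{g\in F}g^{-1}Y_p\Big)\qquad(0\le p<L).
\]
These sets are open and $T$-invariant. They satisfy $FY_{p+1}\subset Y_p$ and $m(X\setminus Y_{p+1})\le n|F|\,m(X\setminus Y_p)$. In particular $m(Y_L)>1-\delta$.

For $p=L,L-1,\dots,1$, choose $T$-invariant functions $h_p\in C_c(Y_p)$ with values in $[0,1]$, such that $h_L=1$ on a set of measure greater than $1-\delta$, and $h_p=1$ on $F\cdot\supp h_{p+1}$ for $p<L$. To do so, apply Urysohn's lemma and then take the maximum over each $T$-orbit. Put $h=\frac1L\sum_{p=1}^Lh_p$. Then $m(\{h\ne1\})<\delta$. For $g\in F$ we have $h_p(gx)\ge h_{p+1}(x)$, and so $h(gx)\ge h(x)-1/L$. As $F$ is symmetric,
\[
|h(gx)-h(x)|\le1/L\le\eps\qquad(g\in F,\ x\in X).
\]

\emph{Step 4: the map.} The formula $f\otimes e_{ij}\mapsto u_{g_{l,i}}fu_{g_{l,j}}^*$ defines a $*$-homomorphism $C_0(U_l)\otimes M_n\to J$. For different $l$ these have orthogonal ranges. Since $h1_{U_l}\in C_c(U_l)$, the formula
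\[
\varphi(e_{ij})=\sum_lu_{g_{l,i}}(h1_{U_l})u_{g_{l,j}}^*
\]
defines a c.p.c.\ order zero map. We have $\varphi(1)=h$ because $h$ is $T$-invariant.

Represent $C^*(G)$ on the $\ell^2$-space of an orbit in $X$, by $f\xi_x=f(x)\xi_x$ and $u_g\xi_x=\xi_{gx}$, where $(\xi_x)$ is the standard basis. This representation is isometric on $J$, since $J$ is simple. Let $g\in F$ and $f\in\cF$. If $x\notin Y_0$, then $h(x)=h(gx)=0$, so both commutators in (2) vanish on $\xi_x$. If $x\in Y_0$, then \eqref{good} shows that they vanish on $\xi_x$ unless $c(x)=j$, and in that case
\begin{align*}
[\varphi(e_{ij}),u_g]\,\xi_x&=\big(h(gx)-h(x)\big)\,\xi_{gT^{i-j}x},\\
[\varphi(e_{ij}),f]\,\xi_x&=h(x)\big(f(x)-f(T^{i-j}x)\big)\,\xi_{T^{i-j}x}.
\end{align*}
Both operators are weighted partial permutations of the basis with weights of modulus at most $\eps$. This proves (2).
\end{proof}

\begin{thm}\label{W}
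$J\cong\cW$.
\end{thm}

\begin{proof}
By Proposition~\ref{inv} and (R2), it suffices to verify the hypothesis of (R1). Let $n,\eps,\mathfrak F,a,b$ be as there. We may assume that $\|\E(a)\|=1$.

We first find a nonzero function below $a$. Choose a point of $X$ with trivial stabiliser at which $\E(a)>1/2$. Approximate $a$ by a finite sum $\sum f_gu_g$, and let $e\in C_c(X)$ be a positive contraction that equals $1$ at this point and has small support. We can arrange that
\[
\|eae-e\E(a)e\|<\tfrac14,\qquad\|e\E(a)e\|>\tfrac12 .
\]
Then $a_0=(e\E(a)e-\frac14)_+$ is a nonzero element of $C_0(X)_+$ with $a_0\precsim eae\precsim a$.

Put $O=\{a_0>0\}$ and take $\delta$ from Proposition~\ref{comp}. Finite sums $\sum f_gu_g$ are dense in $J$. So Proposition~\ref{oz} gives a c.p.c.\ order zero map $\varphi$ that satisfies the commutator condition in (R1), with $h=\varphi(1)\in C_c(X)$ and $m(\{h\ne1\})<\delta$.

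Choose a positive contraction $k\in C_c(X)$ with $\|b(1-k)b\|<\eps/2$, and $\eps'>0$ with $\eps'\|b\|^2<\eps/2$. Put $d=(k(1-h)-\eps')_+$. Then $\|b(1-h)b-bdb\|<\eps$, so
\[
(b^2-b\varphi(1)b-\eps)_+\precsim bdb\precsim d .
\]
The support of $d$ is a compact subset of $\{h\neq1\}$, so $\supp d\prec O$. Enlarging the pieces slightly and using a partition of unity, write $d=\sum_id_i$ with $d_i\in C_c(X)_+$, where the sets $g_i\supp d_i$ are pairwise disjoint subsets of $O$. The element $z=\sum_iu_{g_i}d_i^{1/2}$ satisfies $z^*z=d$ and $zz^*\in\overline{a_0Ja_0}$. Hence $d\precsim a_0\precsim a$.
\end{proof}

\section{Proof of Theorem~\ref{C}}\label{sec:ext}

Part (1) follows from Proposition~\ref{inv} and Theorem~\ref{W}. It gives the forward implication in (2), since an isomorphism preserves the smallest nonzero ideal.

For the converse, put $G_i=V_i\rtimes H_i$, with ideal $J_i$, canonical trace $\tau_i$ and trivial representation $\epsilon_i$. Let $\theta\colon C^*(H_1)\to C^*(H_2)$ be an isomorphism. The map $\epsilon_2\circ\theta$ is given by a character $\omega$ of $H_1$. After composing $\theta$ with the automorphism $u_g\mapsto\overline{\omega(g)}u_g$, we may assume that $\epsilon_2\circ\theta=\epsilon_1$. By (R4)(b),
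\begin{equation}\label{pair}
(\tau_2\circ\theta)_*=(\tau_1)_*\quad\text{on }K_0(C^*(H_1)).
\end{equation}
In Theorems~\ref{A} and~\ref{B}, $\theta$ comes from a group isomorphism, and then \eqref{pair} is immediate.

Choose isomorphisms $J_i\to\cW$. Since $J_i$ is an essential ideal, they extend to unital embeddings $\psi_i\colon C^*(G_i)\to M(\cW)$, and
\[
\psi_i(C^*(G_i))=\cW+\psi_i(C^*(H_i)).
\]
The states $\tau_{\cW}\circ\psi_i$ and $\tau_i$ restrict to the same state of $J_i$, by uniqueness of the trace. A state of an ideal has a unique state extension, so $\tau_{\cW}\circ\psi_i=\tau_i$.

Let $I$ be the kernel of $\epsilon_1$ in $C^*(H_1)$. It is separable and nuclear. It satisfies the UCT because its unitisation $C^*(H_1)$ does. Consider
\[
\beta_1=\pi\circ\psi_1|_I,\qquad\beta_2=\pi\circ\psi_2\circ\theta|_I .
\]
Since $C^*(H_i)\cap J_i=0$, these are restrictions of injective unital maps on $C^*(H_1)$. So they are injective and their ranges do not contain $1$. They induce the same map $K_0(I)\to\R$, by \eqref{pair}. By (R3) there is a unitary $u\in M(\cW)$ with
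\[
u\psi_1(b)u^*-\psi_2(\theta(b))\in\cW
\]
for all $b\in I$. This also holds for $b=1$, and hence for all $b\in C^*(H_1)$.

Therefore $\operatorname{Ad}u$ maps $\psi_1(C^*(G_1))$ onto $\psi_2(C^*(G_2))$. The resulting isomorphism $C^*(G_1)\to C^*(G_2)$ preserves the canonical traces. It induces $\theta$ on the quotients, so it preserves the trivial representations. \qed

\section{The groups}\label{sec:ex}

\subsection*{A criterion for admissibility}

\begin{lem}\label{crit}
Let $H\le\GL(V)$ be a countable group containing $\Q_{>0}$. Suppose that
\begin{enumerate}
\item[$(*)$] for every Borel probability measure $\nu$ on $X$, every finite $F\subset V\setminus\{0\}$ and every $\eps>0$, there is $g\in H$ with $\sum_{v\in F}\nu(\{x:gv\in W_x\})<\eps$.
\end{enumerate}
Then every finite-index subgroup of $H$ satisfies \textup{(A2)} and \textup{(A3)}.
\end{lem}

\begin{proof}
Condition (A2) is clear. The sets $\Phi_n=\{j/n!:1\le j\le(n!)^2\}\subset\Q_{>0}$ form a F{\o}lner sequence for $(\Q,+)$. So the average of $\langle x,qv\rangle$ over $q\in\Phi_n$ tends to $1$ if $v\in W_x$, and to $0$ otherwise. Consequently, the Fourier coefficient at $v$ of the measure
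\[
\frac1{|\Phi_n|}\sum_{q\in\Phi_n}\big((qg)^{-1}\big)_*\nu
\]
tends to $\nu(\{x:gv\in W_x\})$. By $(*)$, the Haar measure $m$ therefore lies in the weak$^*$ closed convex hull of the $H$-translates of $\nu$, taken in the probability measures on $\widehat V$. This holds for every probability measure $\nu$ on $X$. Taking $\nu$ to be a point mass shows that $H$ acts minimally on $X$.

Let $\rho$ be a nonzero $H$-invariant Radon measure on $X$. Let $K$ be compact with $\rho(K)>0$, and put $\nu=\rho|_K/\rho(K)$. Every translate of $\nu$ is dominated by $\rho/\rho(K)$. Hence
\[
\rho(K)\int f\,dm\le\int f\,d\rho\qquad(f\in C_c(X)_+).
\]
Letting $K$ increase to $X$, we see that $\rho$ is finite and that $\rho(X)m\le\rho$. The two sides have the same total mass, so they are equal. Thus $H$ satisfies (A3).

Now let $H_0\le H$ have finite index. It is ergodic for $m$ by Lemma~\ref{basic}(2). If $\rho$ is an $H_0$-invariant Radon measure, then $\sum_{g\in H/H_0}g_*\rho$ is a multiple of $m$. So $\rho$ has a bounded $H_0$-invariant density, which must be constant. If $Y\subset X$ is nonempty, closed and $H_0$-invariant, then $\bigcup_{g\in H/H_0}gY=X$. So $m(Y)>0$, hence $m(Y)=1$, and $Y=X$.
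\end{proof}

\subsection*{Proof of Theorem~\ref{A}}
Let $\K$ be a number field, and let $\K^\times$ act on $V=\K$ by multiplication. Choose a F{\o}lner sequence $(\Psi_n)$ for $(\K,+)$ with $0\notin\Psi_n$. For $x\in X$ and $v\ne0$, the set $\{g\in\K:gv\in W_x\}$ is a proper subspace. It therefore has infinite index, and so its density in $\Psi_n$ tends to zero. By dominated convergence,
\[
\frac1{|\Psi_n|}\sum_{g\in\Psi_n}\sum_{v\in F}\nu(\{x:gv\in W_x\})\longrightarrow0 .
\]
Thus $\K^\times$ satisfies $(*)$. By Lemma~\ref{crit}, $(\K,H)$ is admissible for every torsion-free subgroup $H$ of finite index in $\K^\times$.

By Dirichlet's unit theorem and unique factorisation of ideals, $\K^\times$ is the product of a finite group and a free abelian group of countably infinite rank. So every such $H$ is isomorphic to $\Q_{>0}$. Theorem~\ref{C} gives $C^*(\K\rtimes H)\cong C^*(\Q\rtimes\Q_{>0})$.

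Now let $H\le\Q_{>0}$ have finite index. The commutator subgroup of $\Q\rtimes H$ is $\Q$. The set $H$ is exactly the set of rational numbers by which conjugations multiply this subgroup. So the abstract group $\Q\rtimes H$ determines the subset $H$ of $\Q$. Finally, $\Q_{>0}$ has continuum many subgroups of index two. \qed

\subsection*{Proof of Theorem~\ref{B}}
We need all positive rational scalars to lie in a finitely generated group. For this we adapt P.~Hall's device \cite{Hall} of combining a shift with a diagonal operator whose eigenvalues are the primes.

\smallskip\emph{The construction.}
Let $R=\Q[y_i:i\in\Z]$. Let $\Delta$ be the multiplicative subgroup of its fraction field generated by
\[
q,\qquad y_i,\qquad1+qy_i\qquad(q\in\Q_{>0},\ i\in\Z).
\]
Let $V$ be the additive group generated by $\Delta$. It is the localisation of $R$ at the elements $y_i$ and $1+qy_i$, and in particular a countable $\Q$-vector space.

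Let $p=(p_i)_{i\in\Z}$ be any enumeration of the primes without repetition. Define automorphisms of the ring $V$ by
\[
t(y_i)=y_{i+1},\qquad a(y_i)=p_iy_i .
\]
They preserve $\Delta$. Let $\Delta$ act on $V$ by multiplication, and put
\[
H_p=\Delta\rtimes\langle a,t\rangle\le\GL(V),\qquad G_p=V\rtimes H_p .
\]
The action of $\Delta\rtimes\langle a,t\rangle$ is faithful because ring automorphisms fix $1$.

\smallskip\emph{The abstract group $H_p$ does not depend on $p$.}
The automorphisms $a_n=t^nat^{-n}$ satisfy $a_n(y_i)=p_{i-n}y_i$, so they commute. Thus $\langle a,t\rangle$ is a quotient of $\Sigma=\Z\wr\Z$. The element $(\prod_na_n^{k_n})t^i$ sends $y_0$ to $(\prod_np_{i-n}^{k_n})y_i$. So $\sigma\mapsto\sigma(y_0)$ is a bijection from $\Sigma$ onto $\{qy_i:q\in\Q_{>0},\,i\in\Z\}$. In particular $\langle a,t\rangle\cong\Sigma$.

By unique factorisation, $\Delta$ is free abelian with basis
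\[
p_i,\ y_i\quad(i\in\Z),\qquad w_\sigma=\sigma(1+y_0)\quad(\sigma\in\Sigma).
\]
The group $\Sigma$ fixes each $p_i$, and
\[
t(y_i)=y_{i+1},\qquad a(y_i)=p_iy_i,\qquad\sigma'(w_\sigma)=w_{\sigma'\sigma}.
\]
As formulas in this basis, these do not depend on the enumeration $p$. Hence all the groups $H_p$ are isomorphic.

The same formulas show that $H_p$ is generated by $a$, $t$, $y_0$ and $1+y_0$. So $G_p$ is generated by these four elements and the translation $e$ by $1\in V$. The group $G_p$ has a normal series with the four torsion-free abelian factors $V$, $\Delta$, $\bigoplus_{\Z}\Z$ and $\Z$. It is therefore torsion-free, left-orderable and solvable of derived length at most four.

\smallskip\emph{The pair $(V,H_p)$ is admissible.}
Condition (A1) is clear. We verify $(*)$ using two claims.

\smallskip\noindent\emph{Claim 1. For each $v\in V\setminus\{0\}$ there is $r(v)\in\N$ such that, for every proper subspace $W\subset V$, fewer than $r(v)$ integers $n$ satisfy $a^n(v)V\subset W$.}

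Write $v=P/d$ with $d\in\Delta$ and $P\in R$. Write $P=P_1+\dots+P_r$, where the $P_j$ are nonzero scalar multiples of distinct monomials. Then $a^n(v)V=a^n(P)V$, and $a^n(P)=\sum_j\beta_j^nP_j$ with distinct positive integers $\beta_j$. For distinct $n_1,\dots,n_r$, the rational matrix $(\beta_j^{n_k})$ is invertible. Indeed, by Rolle's theorem a nonzero real exponential sum with $r$ terms has fewer than $r$ real zeros. So if $a^{n_k}(v)V\subset W$ for all $k$, then $P_1V\subset W$. This is impossible, because $P_1$ is a unit of $V$. Take $r(v)=r$.

\smallskip\noindent\emph{Claim 2. There are finitely supported probability measures $\mu_k$ on $\Delta$ such that $\mu_k(W\cap\Delta)\to0$ for every proper subspace $W\subset V$.}

Let $R_N$ be the space of polynomials in $y_{-N},\dots,y_N$ of degree at most $N$ in each variable. Enumerate $V$ as $v_1,v_2,\dots$. Given $k$, choose $d_k\in\Delta$ and $N=N_k\ge1$ with $v_1,\dots,v_k\in d_k^{-1}R_N$. Put $D=N(2N+1)$. Let $\mu_k$ be the distribution of
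\[
w=d_k^{-1}\prod_{i=-N}^N\prod_{j=1}^N(1+q_{ij}y_i),
\]
where the $q_{ij}$ are independent and uniform in $\{1,\dots,kD\}$.

Let $\ell\colon V\to\Q$ be a nonzero linear functional vanishing on $W$. For large $k$ there is a monomial $\prod_iy_i^{b_i}\in R_N$ with $\ell(d_k^{-1}\prod_iy_i^{b_i})\ne0$. Regard $\ell(w)$ as a polynomial in the variables $q_{ij}$. It has degree at most $D$, and the number just displayed is its coefficient of $\prod_i\prod_{j\le b_i}q_{ij}$. So it is a nonzero polynomial. By the Schwartz--Zippel lemma, it vanishes with probability at most $D/(kD)=1/k$. This proves Claim~2.

\smallskip
Let $x\in X$ and $v\neq0$. By Claim 1, the subspace $\{w\in V:w\,a^n(v)\in W_x\}$ is proper for all but fewer than $r(v)$ values of $n$. So Claim 2 gives, for every $M\ge1$,
\[
\limsup_{k\to\infty}\ \frac1M\sum_{n=1}^M\mu_k(\{w\in\Delta:w\,a^n(v)\in W_x\})\le\frac{r(v)}M .
\]
Given $\nu$, $F$ and $\eps$ as in $(*)$, choose $M$ with $\sum_{v\in F}r(v)<\eps M$. Integrate against $\nu$, using the reverse Fatou lemma, and sum over $v\in F$. For large $k$, the average of $\sum_{v\in F}\nu(\{x:wa^n(v)\in W_x\})$ over $n$ and $w$ is less than $\eps$. So some $g=wa^n\in H_p$ satisfies $(*)$.

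By Lemma~\ref{crit}, $(V,H_p)$ is admissible. By Theorem~\ref{C}, the algebras $C^*(G_p)$ are all isomorphic.

\smallskip\emph{There are continuum many groups.}
In $G_p$, the element $z_i=[a,t^iy_0t^{-i}]$, where $[g,h]=ghg^{-1}h^{-1}$, is the scalar $p_i$. So $z_iez_i^{-1}=e^{p_i}$. Thus $p$ is determined by the group $G_p$ together with the tuple $(a,t,y_0,e)$. A countable group has only countably many such tuples, so each isomorphism class contains $G_p$ for at most countably many $p$. There are continuum many enumerations $p$, and hence continuum many isomorphism classes. \qed

\subsection*{Proof of Corollary~\ref{D}}
(1) Let $\mathcal R$ be the tail equivalence relation on $\{0,1\}^{\N}$ with its usual \'etale topology, and let $G$ run over the groups $\Q\rtimes H$ of Theorem~\ref{A}. The groupoid $\mathcal R\times G$ is minimal and amenable. All its isotropy groups are isomorphic to $G$, so these groupoids are pairwise non-isomorphic. Its $C^*$-algebra is $C^*(\mathcal R)\otimes C^*(G)$, with diagonal $C(\{0,1\}^{\N})\otimes1$. Tensor the isomorphisms of Theorem~\ref{A} with the identity.

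(2) The complex group algebra of a left-orderable group $G$ has only trivial units, so $G\cong(\C G)^\times/\C^\times$.

(3) If $p$ is computable, then $G_p$ has solvable word problem, since the calculations take place in $\Z\wr\Z$ and in a field of rational functions over $\Q$. Up to isomorphism, only countably many finitely generated groups have solvable word problem. So some $G_p$ has unsolvable word problem. \qed

\end{document}
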